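\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cdim}{Cdim}
\def\E{\mathcal E}
\def\e{\varepsilon}
\def\Sp{\mathrm{Sp}}
\def\Tk{\mathrm{Th}}
\def\Pe{\mathrm{Pe}}

\begin{document}
\begin{center}
{\Large\bf Iterated $p$-energies of a compact metric space,\\ its microsets and conformal Hausdorff dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The critical index of the discrete $p$-energies of annuli is known to be the Ahlfors regular, or Assouad, conformal dimension. We show that the same local energies determine the conformal Hausdorff dimension of every compact doubling metric space. Using the energies at one scale as conductances at the scale above gives a decreasing sequence of functions. Its pointwise convergence to zero characterizes the conformal Hausdorff dimension, while its uniform convergence characterizes the conformal Assouad dimension. We also prove that the latter is always the conformal Hausdorff dimension of a microset. In particular, the two agree for all compact quasiself-similar spaces, with no connectedness assumption. Finally, we compute the conformal Hausdorff dimension of every Bedford--McMullen carpet.
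\end{abstract}

\section{Introduction}

Consider the set $\{0\}\cup\{1/n: n\ge1\}$. It is countable, so its Hausdorff dimension is zero in every metric. On the other hand, suitable magnifications of it converge to an interval, and so no quasisymmetric change of metric brings its Assouad dimension below one. The example separates two invariants of a metric space $(X,d)$, the conformal Hausdorff dimension and the conformal Assouad dimension:
\[
\Cdim_HX=\inf_D\dim_H(X,D),\qquad \Cdim_AX=\inf_D\dim_A(X,D).
\]
Here $D$ ranges over the metrics quasisymmetric to $d$. For compact, doubling, uniformly perfect spaces, $\Cdim_AX$ is the Ahlfors regular conformal dimension \cite[Proposition 2.2.6]{MT}.

Kigami \cite[Section 19]{Ki} characterized the Ahlfors regular conformal dimension of a space carrying a suitable partition. One takes the $p$-energy of the annulus around a cell, computed $k$ levels below the cell, and forms the supremum over all cells. The dimension is the critical $p$ for the decay of this supremum as $k\to\infty$. The corresponding theorem for combinatorial modulus is due to Carrasco Piaggio \cite{CP}, and to Keith and Kleiner in unpublished work, following Keith and Laakso \cite{KL}. Murugan \cite{Mu} extended it to $\Cdim_A$ of all compact doubling spaces.

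Because of the supremum, these results give only an upper bound for $\Cdim_H$. Lower bounds for $\Cdim_H$ have come from rich families of curves or measures \cite{Pa,BT,Ha,BHL}. Finer upper bounds have come from weights on hyperbolic fillings, notably in the work of Miller and Tian \cite{MiT}. Eriksson-Bique \cite{EB} proved $\Cdim_H=\Cdim_A$ for quasiself-similar spaces that are connected and locally connected, and for combinatorially Loewner spaces. We know of no earlier characterization of $\Cdim_H$ by energies or moduli that holds for general doubling spaces. This paper goes beyond these results in three directions.

The first is such a characterization, Theorem~\ref{main}. We replace the supremum over cells by an iteration, in which the energies of small annuli serve as conductances in large ones. Doubling is the only hypothesis, and it cannot be omitted. The theorem of Carrasco Piaggio, Kigami and Murugan reappears as the case of uniform convergence.

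The second strengthens the lower bound in that theorem. The critical index of \cite{Ki} is the conformal \emph{Hausdorff} dimension of some microset (Theorem~\ref{micro}). This is a conformal counterpart of Furstenberg's theorem on the Assouad dimension \cite{Fu,KOR}. It removes both connectedness assumptions from the theorem of \cite{EB} on quasiself-similar spaces.

The third concerns spaces on which the two dimensions differ. Mackay \cite{Ma} found $\Cdim_A$ of Bedford--McMullen carpets. Binder, Hakobyan and Li \cite{BHL} proved that carpets with uniform fibres and no empty column are minimal for $\Cdim_H$, and raised the non-uniform case. According to the current version of \cite{BHL}, Anttila \cite{An} has since proved $\Cdim_H<\dim_H$ for non-uniform fibres when no column is empty or full. We know \cite{An} only through that account, and any further overlap in that case should be credited to it. Theorem~\ref{carpet} gives the exact value for every carpet.

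Several ideas are borrowed. Building a metric from multiplicative weights with a positive lower bound goes back to \cite{KL,CP}; see also \cite{Ki,MiT}. We implement it by gluing functions instead of estimating paths. Iterating covers by balls of different sizes is the key idea of \cite{EB}. Our lower bound for carpets uses the Cantor subsets of \cite{BHL} and the H\"older argument of \cite{Pa}. The truncated iteration is modelled on value iteration in optimal stopping.

Section~\ref{SUM} states the results. Section~\ref{GLU} contains the gluing lemma, and Section~\ref{CON} uses it to construct metrics. The three theorems are proved in Sections~\ref{CRI}, \ref{MIC} and \ref{CAR}.

\section{Summary of the main results}\label{SUM}

Throughout, $(X,d)$ is compact and $0<\diam X\le1$. Balls $B(x,r)$ are closed, and $tB$ is the ball with the same centre as $B$ and $t$ times its radius. We write $\osc(f;A)=\sup_Af-\inf_Af$. A \emph{cutoff} for a ball $B$ is a function $f:X\to[0,1]$, not necessarily continuous, with $f=1$ on $B$ and $f=0$ outside $2B$.

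A metric $D$ is \emph{quasisymmetric} to $d$ if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,z)\le t\,d(x,y)$ implies $D(x,z)\le\eta(t)D(x,y)$. In that case, for sets with $A\cap A'\ne\emptyset$,
\begin{equation}\label{Q}
\diam A'\le t\diam A\quad\Longrightarrow\quad \diam_DA'\le2\eta(3t)\diam_DA .
\end{equation}
To see this, take $x\in A\cap A'$ and $y\in A$ with $d(x,y)\ge\frac13\diam A$.

\begin{Def}
Let $a\in(0,1/100]$. For $n\ge0$ choose a maximal set $T_n\subseteq X$ with mutual distances $>a^n$. Let $T$ be the disjoint union of the $T_n$, and write $T_0=\{\phi\}$. For $w\in T_n$ set $|w|=n$ and
\[
B_w=B(w,a^n),\quad S(w)=T_{n+1}\cap3B_w,\quad \tau_w=a^{-n}\diam(10B_w).
\]
For a function $f$ put $\nabla_wf=\osc(f;3B_w)$.

A \emph{floor} is a nondecreasing function $\psi:[0,\infty)\to[0,1/2]$ which is positive on $(0,\infty)$ and constant on $[a,\infty)$. We write $\e=\psi(a)$ and $\e_w=\psi(\tau_w)$.
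\end{Def}

The floor limits how fast a quasisymmetric metric may shrink from one scale to the next. We let it depend on $\tau_w$ in order to include spaces that are not uniformly perfect.

\begin{Def}
For $p>0$ and $V:T\to[0,\infty)$ define
\[
\E_pV(w)=\min\Big\{\sum_{u\in S(w)}V(u)\,(\nabla_uf+\e_w)^p: f\text{ is a cutoff for }B_w\Big\}.
\]
The \emph{iterated $p$-energies} are $V_0=1$ and $V_{n+1}=\min\{1,\E_pV_n\}$.
\end{Def}

The minimum exists, because $f$ may be taken constant on the atoms of the finite algebra generated by $B_w$, $2B_w$ and the $3B_u$. Apart from the floor, $\E_p1(w)$ is the version for nets of the energy of an annulus in \cite{Ki}, with $a$ the ratio of the two scales. The operator $\E_p$ is monotone, positively homogeneous, and commutes with decreasing limits. Hence $V_n$ decreases to the largest $V:T\to[0,1]$ satisfying $V\le\E_pV$.

\begin{Th}\label{main}
Let $X$ be a compact doubling metric space. Then
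\begin{align*}
\Cdim_HX&=\inf\{p: V_n\to0\text{ pointwise for some $a$ and some floor}\},\\
\Cdim_AX&=\inf\{p: V_n\to0\text{ uniformly for some $a$ and some constant floor}\}.
\end{align*}
In each case, if $p$ exceeds the dimension, the convergence holds for all sufficiently small $a$, all choices of nets, and a suitable floor.
\end{Th}

Thus $\Cdim_HX$ is the critical index for a Liouville property, namely that $V\le\E_pV$ has no bounded nonnegative solution other than $0$. The second formula is in substance the known theorem \cite{CP,Ki,Mu}. We include its short proof because we use it.

A \emph{microset} of $X$ is a pointed Gromov--Hausdorff limit of the rescaled balls $(B(x_j,3R_j),d/R_j,x_j)$, where $R_j\to0$.

\begin{Th}\label{micro}
For every compact doubling metric space $X$,
\[
\Cdim_AX=\max\{\Cdim_HY: Y\text{ is a microset of }X\}.
\]
\end{Th}

Call $X$ \emph{quasiself-similar} if there are $\eta$ and $\delta>0$ such that every open ball has an $\eta$-quasisymmetric embedding into $X$ whose image has diameter at least $\delta$. Unlike \cite{EB}, we do not require the image to be open.

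\begin{Cor}\label{qss}
Every compact quasiself-similar space satisfies $\Cdim_HX=\Cdim_AX$.
\end{Cor}

Finally, let $2\le m<M$ be integers and let $\mathcal D\subseteq\{0,\dots,m-1\}\times\{0,\dots,M-1\}$ be nonempty. The associated Bedford--McMullen carpet is
\[
\Lambda=\Big\{\sum_{l\ge1}(i_lm^{-l},j_lM^{-l}):(i_l,j_l)\in\mathcal D\text{ for all }l\Big\}.
\]
Put $N_i=\#\{j:(i,j)\in\mathcal D\}$. Column $i$ is \emph{empty} if $N_i=0$ and \emph{full} if $N_i=M$. Let $t$ be the number of full columns. If no column is empty, let $s_*$ be the unique positive solution of
\[
\sum_{i=0}^{m-1}N_i^{-1/s_*}=\frac mM
\]
when all $N_i\ge2$, and let $s_*=0$ when some $N_i=1$.

\begin{Th}\label{carpet}
We have $\Cdim_H\Lambda=\max\{Q_1,Q_2\}$, where
\[
Q_1=\begin{cases}1+s_*&\text{if no column is empty,}\\0&\text{otherwise,}\end{cases}
\qquad
Q_2=\begin{cases}1+\dfrac{\log t}{\log m}&\text{if }t\ge1,\\0&\text{otherwise.}\end{cases}
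\]
\end{Th}

For example, if $m=2$, $M=3$ and $(N_0,N_1)=(1,2)$, then $\Cdim_H\Lambda=1$, whereas $\dim_H\Lambda\approx1.35$ and $\Cdim_A\Lambda\approx1.63$.

\section{Gluing of cutoff functions}\label{GLU}

This section gives the device by which we pass from one scale to a finer one. Its estimate contains no overlap constant, so it can be iterated without loss.

\begin{Lem}\label{glue}
Let finitely many balls $B_i$ of radii $r_i$ cover $X$, and let $f_i$ be a cutoff for $B_i$. For a bounded function $F$, let $\underline F_i$ and $\overline F_i$ be its infimum and supremum on $3B_i$. Define
\[
F^\sharp(x)=\max\{\underline F_i+(\overline F_i-\underline F_i)f_i(x): x\in3B_i\}.
\]
Then $F(x)\le F^\sharp(x)\le\max\{\overline F_i:x\in3B_i\}$. Moreover, if $\diam A\le\min_ir_i$, then
\[
\osc(F^\sharp;A)\le\max_i\ \osc(F;3B_i)\osc(f_i;A).
\]
\end{Lem}

\begin{proof}
Choose $j$ with $x\in B_j$. The $j$-th term equals $\overline F_j\ge F(x)$, and the first assertion follows. If $x\in3B_i\setminus2B_i$, the $i$-th term equals $\underline F_i\le F(x)$. Hence the maximum is attained at some $i$ with $x\in2B_i$. If $x,y\in A$, then $y\in3B_i$ for this $i$, and so
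\[
F^\sharp(x)-F^\sharp(y)\le(\overline F_i-\underline F_i)(f_i(x)-f_i(y)).\qedhere
\]
\end{proof}

\section{Construction of a quasisymmetric metric}\label{CON}

In this section $X$ need not be doubling. We fix $a$, the nets, a floor, and an arbitrary cutoff $f_w$ for each $B_w$. The following facts about $w\in T_n$ and $u\in T_{n+1}$ will be used freely.
\begin{itemize}
\item If $u\in S(w)$, then $4B_u\subseteq4B_w$.
\item If $f$ is a cutoff for $B_w$ and $\nabla_uf\ne0$, then $3B_u$ meets both $2B_w$ and $X\setminus B_w$. Hence $d(u,w)\le(2+3a)a^n$, $u\in S(w)$, $\tau_w>1$ and $\e_w=\e$.
\end{itemize}

\begin{Prop}\label{metric}
There are a function $g:T\to[0,1]$, a map $\pi:T\setminus\{\phi\}\to T$ and a metric $D$ quasisymmetric to $d$ with the following properties. Put $\lambda=1-\e/2$, $K=2/\e$ and $g_n(x)=\max\{g(w):w\in T_n,\ x\in4B_w\}$.

{\rm(1)} $g(\phi)=1$. If $w=\pi(u)$, then $u\in S(w)$ and
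\[
\tfrac12\e_wg(w)\le g(u)\le\min\{\lambda,\nabla_uf_w+\e_w\}\,g(w).
\]

{\rm(2)} $g(w)\le Kg(w')$ whenever $w,w'\in T_n$ and $d(w,w')\le10a^n$.

{\rm(3)} There is $C\ge1$ such that $C^{-1}g_n(x)\le D(x,y)\le Cg_n(x)$ whenever $4a^{n+1}<d(x,y)\le4a^n$.
\end{Prop}

\begin{proof}
\emph{Step 1: the weights.} For $w\in T_n$ let $\chi_w$ be an $a^{-n}$-Lipschitz cutoff for $B_w$, and put $\tilde f_w=(1-\e)f_w+\e\chi_w$. For $u\in S(w)$ set
\[
\rho_w(u)=(1-\e)\nabla_uf_w+\e_w/2 .
\]
We have $\nabla_u\chi_w\le6a\le1/2$, and $\nabla_u\chi_w=0$ unless $\e_w=\e$. Therefore $\nabla_u\tilde f_w\le\rho_w(u)\le\lambda$. Define $g(\phi)=1$ and
\[
g(u)=\max\{g(w)\rho_w(u):u\in S(w)\},
\]
and let $\pi(u)$ be a maximizing $w$. This gives (1).

We prove (2) by induction, the case $n=0$ being trivial. Let $u\ne u'$ be points of $T_{n+1}$ with $d(u,u')\le10a^{n+1}$, and let $w=\pi(u)$. Any $w'\in T_n$ with $u'\in S(w')$ has $u,u'\in10B_{w'}$, so $\tau_{w'}>a$ and $g(u')\ge\e g(w')/2$. If $u'\in S(w)$, this gives $g(u')\ge g(w)/K\ge g(u)/K$.

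Otherwise $d(u,w)>(3-10a)a^n>(2+3a)a^n$. Then $\nabla_uf_w=0$ and $g(u)\le\e g(w)/2$. Choose $w'\in T_n$ with $u'\in B_{w'}$. Since $d(w,w')\le10a^n$,
\[
g(u')\ge\tfrac\e2g(w')\ge\tfrac\e{2K}g(w)\ge g(u)/K .
\]
This proves (2).

By (1), $g_{n+1}\le\lambda g_n$. Next suppose $d(x,y)\le4a^n$, and take $w\in T_n$ and $u\in T_{n+1}$ with $x\in B_w\cap B_u$. Then $\tau_w\ge a^{-n}d(x,y)$ and $g(u)\ge\e_wg(w)/2$. By (2),
\begin{equation}\label{low}
g_{n+1}(x)\ge(2K)^{-1}\psi\big(a^{-n}d(x,y)\big)\,g_n(x).
\end{equation}

\emph{Step 2: a family of functions.} Fix $w\in T$ and put $F^w_{|w|+1}=g(w)\tilde f_w$. For $j>|w|$ let $F^w_{j+1}=(F^w_j)^\sharp$, formed with the balls $B_v$ and the cutoffs $\tilde f_v$, $v\in T_j$. Since $g(v)\nabla_u\tilde f_v\le g(u)$ for all $v\in T_j$ and $u\in T_{j+1}$, Lemma~\ref{glue} and induction give
\[
\nabla_vF^w_j\le g(v)\quad(v\in T_j),\qquad 0\le F^w_{j+1}-F^w_j\le g_j .
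\]
Thus $F^w_j$ increases to a function $F^w$ with $0\le F^w-F^w_j\le g_j/(1-\lambda)$. The function $F^w$ takes values in $[0,g(w)]$ and equals $g(w)$ on $B_w$. It vanishes outside $3B_w$, because the $j$-th gluing enlarges the support by at most $6a^j$. Define
\[
D(x,y)=\sup_{w\in T}|F^w(x)-F^w(y)| .
\]

\emph{Step 3: estimates for $D$.} We claim that $D(x,y)\le Cg_j(x)$ if $d(x,y)\le a^j$. By (2), $g_j(y)\le Kg_j(x)$. Choose $v\in T_j$ with $x\in B_v$, so that $y\in3B_v$. If $|w|<j$, then
\[
|F^w(x)-F^w(y)|\le g(v)+\frac{g_j(x)+g_j(y)}{1-\lambda}.
\]
If $|w|\ge j$, then $0\le F^w\le g_{|w|}\le g_j$ everywhere. The claim follows.

Now let $4a^{n+1}<d(x,y)\le4a^n$, and denote this $n$ by $n(x,y)$. Take $w\in T_{n+1}$ with $x\in B_w$. Then $y\notin3B_w$, so $D(x,y)\ge g(w)\ge g_{n+1}(x)/K$. By \eqref{low} this is at least $C^{-1}g_n(x)$. For $n\ge1$, the claim and \eqref{low} give $D(x,y)\le Cg_{n-1}(x)\le C'g_n(x)$. For $n=0$ we have $D\le1=g_0$. This proves (3). Also $g_n(x)>0$ by \eqref{low}, so $D$ is a metric.

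Finally, let $n=n(x,y)$ and $n'=n(x,z)$. By (3), $g_{j+1}\le\lambda g_j$ and \eqref{low},
\[
\frac{D(x,z)}{D(x,y)}\le C^2\cdot\begin{cases}\lambda^{n'-n}&\text{if }n'\ge n,\\ \big(2K/\psi(a^{n-n'+1})\big)^{n-n'}&\text{if }n'<n.\end{cases}
\]
Since $d(x,z)/d(x,y)$ is comparable to $a^{n'-n}$, the metric $D$ is quasisymmetric to $d$.
\end{proof}

We regard $T$ as a tree with parent map $\pi$. If $x\in4B_u$, then $3B_u\subseteq B(x,7a^{|u|})$ and $x\in4B_{\pi(u)}$. Hence the proposition yields
\begin{align}
\diam_D(4B_v)&\le Cg(v),\label{d1}\\
\diam_DB(x,4a^n)&\le C\prod_{j<n}\Big(\e+\max_{w\in T_j}\osc\big(f_w;B(x,7a^{j+1})\big)\Big).\label{d2}
\end{align}

\section{Critical indices of iterated $p$-energies}\label{CRI}

We now prove Theorem~\ref{main}. The space $X$ is assumed to be doubling until Proposition~\ref{nondoubling}.

\subsection{From energies to metrics}

\begin{Lem}\label{suffH}
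If $V_n\to0$ pointwise, then $\Cdim_HX\le p$.
\end{Lem}

\begin{proof}
Choose $0=n_0<n_1<\cdots$ with $\sum_{w\in T_{n_i}}V_{n_{i+1}-n_i}(w)\le2^{-i}$. For $n_i\le|w|<n_{i+1}$, let $f_w$ attain the minimum defining $\E_pV_{n_{i+1}-|w|-1}(w)$. Apply Proposition~\ref{metric}.

Fix $i$, and put $U(w)=V_{n_{i+1}-|w|}(w)$ for $n_i\le|w|\le n_{i+1}$. Then $U=1$ on $T_{n_{i+1}}$, and whenever $U(w)<1$,
\begin{equation}\label{super}
\sum_{\pi(u)=w}g(u)^pU(u)\le g(w)^pU(w).
\end{equation}
Descend the tree from $T_{n_i}$, and let $\Pi$ be the set of vertices at which $U=1$ for the first time. By \eqref{super}, $\sum_{v\in\Pi}g(v)^p\le2^{-i}$. Every vertex of $T_{n_{i+1}}$ lies in $\Pi$ or has an ancestor there, so the balls $4B_v$, $v\in\Pi$, cover $X$. By \eqref{d1}, $\dim_H(X,D)\le p$.
\end{proof}

\begin{Lem}\label{suffA}
If the floor is constant and $V_n\to0$ uniformly, then $\Cdim_AX\le p$.
\end{Lem}

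\begin{proof}
Choose $N$ with $\sup V_N<1$ and put $U=V_{N-1}$. Then $\E_pU=V_N\le U$ and $\e^{pN}\le U\le1$. Let $f_w$ attain $\E_pU(w)$ and apply Proposition~\ref{metric}. Now \eqref{super} holds at every vertex.

Let $x\in X$ and $0<r<R$. Let $n$ be the least integer with $g_n(x)\le CR$, where $C$ is the constant in Proposition~\ref{metric}(3). Then $B_D(x,R)\subseteq B(x,4a^n)$. The set $W=T_n\cap B(x,8a^n)$ has bounded cardinality, and $g\le KCR$ on $W$.

Descend from $W$, and let $\Pi$ be the set of vertices at which $g\le r$ for the first time. On $\Pi\setminus W$ we have $g\ge\e r/2$, so \eqref{super} gives $\#\Pi\le C'(R/r)^p$. Any $y\in B(x,4a^n)$ lies in $B_u$ for vertices $u$ of arbitrarily large level, and the ancestor of such a $u$ in $T_n$ belongs to $W$. Hence the balls $4B_v$, $v\in\Pi$, cover $B_D(x,R)$. By \eqref{d1}, $\dim_A(X,D)\le p$.
\end{proof}

\subsection{From metrics to energies}

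Let $D$ be any metric quasisymmetric to $d$, with control function $\eta$. Put $H(w)=\diam_D(10B_w)$. If $2B_w=X$, let $f_w=1$. Otherwise let
\[
f_w(x)=\min\Big\{1,\frac{\dist_D(x,X\setminus2B_w)}{\dist_D(B_w,X\setminus2B_w)}\Big\}.
\]
The denominator is at least $H(w)/C_1$, where $C_1=2\eta(11)$. If $\nabla_uf_w\ne0$, then $\tau_w>1$, and \eqref{Q} gives $\diam_D(3B_u)\le2\eta(18a)H(w)$. Therefore, for $u\in S(w)$,
\begin{equation}\label{grad}
H(w)\nabla_uf_w\le C_1H(u),\qquad \nabla_uf_w\le\omega(a):=2C_1\eta(18a).
\end{equation}
Note that $\omega(a)\to0$ as $a\to0$.

\begin{Lem}\label{necA}
If $\dim_A(X,D)<p$, then for all small $a$ there is a constant floor with $V_n\le2^{-n}$.
\end{Lem}

\begin{proof}
Fix $q$ with $\dim_A(X,D)<q<p$. Distinct $u,u'\in S(w)$ satisfy $H(u)\le2\eta(10)D(u,u')$. By \eqref{grad}, the $u\in S(w)$ with $\nabla_uf_w\ge r$ are $crH(w)$-separated in a set of $D$-diameter $H(w)$. Their number is therefore at most $Cr^{-q}$, with $C$ independent of $a$ and $w$. Summing over dyadic $r\le\omega(a)$ gives $\sum_u(\nabla_uf_w)^p\le C\omega(a)^{p-q}$. This is at most $1/4$ for small $a$. Since $\#S(w)$ is bounded, a small constant floor gives $\E_p1\le1/2$. Hence $V_n\le2^{-n}$.
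\end{proof}

\begin{Lem}\label{necH}
If $\dim_H(X,D)<p$, then for all small $a$ there is a floor for which $V_n\to0$ pointwise.
\end{Lem}

\begin{proof}
Fix $q$ with $\dim_H(X,D)<q<p$. Put $H^+(w)=\diam_DB(w,13a^{|w|-1})$. Define $\psi(0)=0$ and
\[
\psi(\tau)=\min\Big\{a,\ \Big[2\eta\Big(\frac{78}{a\min\{\tau,a\}}\Big)\Big]^{-1}\Big\}\qquad(\tau>0).
\]
By \eqref{Q}, $\e_wH^+(w)\le H(w)$. Let $h(w)=\max\{H(w),\e H^+(w)\}$. Then $h(w)=H(w)$ if $\tau_w\ge a$. For every $w$ and every $u\in S(w)$,
\[
\e_wh(w)\le\e H(w)\le\e H^+(u)\le h(u).
\]
Together with \eqref{grad}, this shows $(\nabla_uf_w+\e_w)h(w)\le(C_1+1)h(u)$. Also $\nabla_uf_w+\e_w\le\omega(a)+a$. Hence
\begin{equation}\label{lyap}
(\nabla_uf_w+\e_w)^ph(w)^q\le\zeta(a)h(u)^q,\qquad \zeta(a)=(C_1+1)^q(\omega(a)+a)^{p-q}.
\end{equation}
By doubling, each $u$ belongs to at most $N$ of the sets $S(w)$, with $N$ independent of $a$. Take $a$ so small that $N\zeta(a)\le1$.

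Suppose $0\le V\le1$ and $V\le\E_pV$. By \eqref{lyap}, the function $\Phi=h^qV$ satisfies
\begin{equation}\label{sub}
\Phi(w)\le N^{-1}\sum_{u\in S(w)}\Phi(u).
\end{equation}
Fix $w_0\in T$ and $\delta>0$. Cover $X$ by finitely many small open sets $A_i$ with $\sum_i(\diam_DA_i)^q<\delta$. If $\diam A_i>0$, define $n_i$ by $a^{n_i+1}<\diam A_i\le a^{n_i}$. If $A_i=\{x\}$, choose $n_i$ so large that $B(x,20a^{n_i-1})=\{x\}$. We may assume that all $n_i>|w_0|$. Let
\[
\Pi_i=\{v\in T_{n_i}:4B_v\cap A_i\ne\emptyset\},\qquad\Pi=\bigcup_i\Pi_i .
\]
The sets $\Pi_i$ have bounded cardinality. For $v\in\Pi_i$ we have
\begin{equation}\label{size}
h(v)\le2\eta(60/a)\diam_DA_i .
\end{equation}
Indeed, if $A_i$ is a single point, then $h(v)=0$. Otherwise $A_i\subseteq10B_v$, so $\tau_v>a$ and $h(v)=H(v)$, and \eqref{Q} applies.

Consider an infinite path $w_0,w_1,\dots$ with $w_{j+1}\in S(w_j)$. The nested compact balls $4B_{w_j}$ have a common point, which lies in some $A_i$. So the path meets $\Pi$ by level $\max_in_i$. At most $N^j$ paths of length $j$ end at a given vertex. Iterating \eqref{sub} until $\Pi$ is reached, we obtain
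\[
\Phi(w_0)\le\sum_{v\in\Pi}\Phi(v)\le\sum_{v\in\Pi}h(v)^q\le C\delta ,
\]
with $C$ independent of $\delta$. Thus $V(w_0)=0$ if $h(w_0)>0$. If $h(w_0)=0$, then $\tau_{w_0}=0$, so $\e_{w_0}=0$ and $V(w_0)\le\E_pV(w_0)=0$. Applying this to $V=\lim V_n$ finishes the proof.
\end{proof}

Lemmas~\ref{suffH}--\ref{necH} prove Theorem~\ref{main}.

\subsection{Spaces that are not doubling}

Without doubling, a nonlocal version of the characterization remains true. Given $a$, nets, a floor and cutoffs $(f_w)$, define $G(\phi)=1$ and
\[
G(u)=\max\{G(w)(\nabla_uf_w+\e_w):u\in S(w)\}.
\]

\begin{Prop}\label{nondoubling}
For every compact metric space, $\Cdim_HX$ is the infimum of the $p$ for which some choice of these data admits covers of $X$ by balls $4B_v$ with $\sum_vG(v)^p$ arbitrarily small.
\end{Prop}

\begin{proof}
The function $g$ of Proposition~\ref{metric} satisfies $g\le G$, so \eqref{d1} gives one inequality. For the other, note that \eqref{lyap} and \eqref{size} were proved without doubling. If $\zeta(a)\le1$, then \eqref{lyap} gives $G^p\le h^q/h(\phi)^q$ by induction. For each $A_i$ choose one $v\in T_{n_i}$ with $B_v\cap A_i\ne\emptyset$. Then $A_i\subseteq4B_v$, and \eqref{size} applies.
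\end{proof}

The local recursion itself does require doubling.

\begin{Ex}
Let $X=\{0\}\cup\{2^{-j}e_{j,i}:1\le i\le j\}\subset\ell^\infty$, where the $e_{j,i}$ are distinct coordinate vectors. This compact set is countable, so $\Cdim_HX=0$. Given $a$ and $n\ge1$, let $Z_n$ consist of the $j$ points of norm $2^{-j}\in(a^n,2a^n]$. Then $Z_n\subseteq T_n$. Each $w\in Z_n$ satisfies $\tau_w>1$ and $Z_{n+1}\subseteq S(w)$. Since $\#Z_n\to\infty$, the indicator $V$ of $\bigcup_{n\ge n_0}Z_n$ satisfies $V\le\E_pV$ for large $n_0$. So $V_n$ does not tend to zero for any $p$, $a$ or floor.
\end{Ex}

\section{Microsets and quasiself-similar spaces}\label{MIC}

In this section $X$ is doubling. The idea is to transfer an efficient cover of a microset back to $X$ and then to iterate it by Lemma~\ref{glue}.

\begin{Def}
Let $j\ge100$. A ball $B(x,R)$ is \emph{$(p,j)$-good} if there are a function $F:X\to[0,1]$ and a finite cover of $X$ by balls $B_i$ with radii in $[R/j,R/100]$ such that $F=1$ on $B(x,R)$, $F=0$ outside $B(x,3R/2)$, and
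\[
\sum_i\osc(F;3B_i)^p\le1/2 .
\]
\end{Def}

\begin{Lem}\label{good}
If every ball of radius less than $1/j$ is $(p,j)$-good, then $\Cdim_AX\le p$.
\end{Lem}

\begin{proof}
Let $Z\subseteq X$ have mutual distances $>r$. For a ball $B$ of radius $R\in[r,1/j)$, let $c(B)$ be the minimum of $\sum_{z\in Z}\osc(f;B(z,3r))^p$ over the cutoffs $f$ for $B$. If $R\le6jr$, doubling gives $c(B)\le C_0$, with $C_0$ independent of $B$, $r$ and $Z$.

If $R\ge6jr$, take $F$ and $(B_i)$ as in the definition, and glue optimal cutoffs for the $B_i$. By Lemma~\ref{glue}, $F^\sharp$ is a cutoff for $B$, and
\[
c(B)\le\sum_i\osc(F;3B_i)^p\,c(B_i)\le\tfrac12\max_ic(B_i).
\]
By induction, $c(B)\le C_0$ always, and $c(B)\le2^{-k}C_0$ if $R\ge6j^kr$.

Apply this with $B=B_w$, $Z=T_{|w|+1}$ and $a$ small. Every $w\ne\phi$ then has a cutoff $f$ with $\sum_u(\nabla_uf)^p\le1/4$. For $w=\phi$ take $f=1$. A small constant floor gives $\E_p1\le1/2$, and Lemma~\ref{suffA} applies.
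\end{proof}

\begin{proof}[Proof of Theorem~\ref{micro}]
Put $p_*=\Cdim_AX$. A microset $Y$ is a subset of a weak tangent of $X$, and $\Cdim_A$ does not increase on passing to weak tangents \cite[Proposition 6.1.7]{MT}. So $\Cdim_HY\le p_*$, and we may assume $p_*>0$.

By Lemma~\ref{good}, for each large $j$ there is a ball $B(x_j,R_j)$ with $R_j<1/j$ that is not $(p_*-1/j,j)$-good. By doubling, along a subsequence the spaces $(B(x_j,3R_j),d/R_j,x_j)$ converge to a microset $(Y,y)$. We show that $\Cdim_HY\ge p_*$.

Suppose instead that $\dim_H(Y,D)<q<p_*$ for a metric $D$ quasisymmetric to that of $Y$. All balls below refer to the original metrics. Choose a $D$-Lipschitz function $F:Y\to[0,1]$ equal to $1$ on $B(y,1.2)$ and to $0$ outside $B(y,1.4)$. There is a finite cover of $Y$ by balls $B(y_i,r_i)$, with $0<r_i\le1/200$, such that
\[
\sum_i\osc(F;B(y_i,7r_i))^q\le1/2 .
\]
To obtain it, take a finite open cover $(A_i)$ with $\sum(\diam_DA_i)^q$ small, pick $y_i\in A_i$, set $r_i=\diam A_i$ and use \eqref{Q}. If $A_i$ is a single point, take $r_i$ so small that $B(y_i,7r_i)=A_i$.

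Let $\varphi_j:B(x_j,3R_j)\to Y$ be maps with $\varphi_j(x_j)=y$ that distort $d/R_j$ by at most $\delta_j$ and have $\delta_j$-dense images, where $\delta_j\to0$. Put $F_j=F\circ\varphi_j$ on $B(x_j,3R_j)$ and $F_j=0$ elsewhere. Choose $z_i$ with $\varphi_j(z_i)$ within $\delta_j$ of $y_i$, and let $B_i=B(z_i,2r_iR_j)$.

For large $j$, we have $F_j=1$ on $B(x_j,R_j)$ and $F_j=0$ outside $B(x_j,3R_j/2)$. The $B_i$ cover $B(x_j,3R_j)$ and have radii in $[R_j/j,R_j/100]$. If $3B_i\subseteq B(x_j,3R_j)$, then $\varphi_j(3B_i)\subseteq B(y_i,7r_i)$. Otherwise $F_j=0$ on $3B_i$. Cover the rest of $X$ by finitely many balls of radius $R_j/100$ centred outside $B(x_j,3R_j)$; the function $F_j$ vanishes on their triples. Since $p_*-1/j\ge q$ for large $j$, the ball $B(x_j,R_j)$ is $(p_*-1/j,j)$-good. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{qss}]
By \eqref{Q}, the given embeddings send $R/2$-separated subsets of an open ball of radius $R$ to $c$-separated subsets of $X$, with $c>0$ fixed. Since $X$ is compact, it is doubling.

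We may assume $\Cdim_AX>0$. Let $Y$ be a microset with $\Cdim_HY=\Cdim_AX$, so that $\diam Y>0$. Restrict the embeddings of the open balls of radius $4R_j$ about $x_j$ to $B(x_j,3R_j)$. By \eqref{Q}, these restrictions are equicontinuous for $d/R_j$, and the diameters of their images are bounded below. By the Arzel\`a--Ascoli theorem, a subsequence converges to a nonconstant $\eta$-quasisymmetric map $Y\to X$, which is an embedding. Hence $\Cdim_HX\ge\Cdim_HY=\Cdim_AX$.
\end{proof}

\section{Example: Bedford--McMullen carpets}\label{CAR}

This section proves Theorem~\ref{carpet}. We give $\Lambda$ the maximum metric and put $\theta=\log m/\log M$. An \emph{approximate square} of level $L$ is the set of points admitting prescribed digits $i_1,\dots,i_L$ and $j_1,\dots,j_{\lfloor\theta L\rfloor}$. Its diameter is at most $Mm^{-L}$. A set of diameter at most $m^{-L}$ meets a bounded number of approximate squares of level $L$. If no column is empty and $p>1$, we write
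\[
z=\sum_iN_i^{-1/(p-1)}.
\]
Since $m/M=m^{1-1/\theta}$, the quantity $z^\theta m^{1-\theta}$ is less than $1$ for $p<1+s_*$ and greater than $1$ for $p>1+s_*$.

If some column is empty and none is full, then $\Cdim_A\Lambda=0$ by \cite{Ma}. If $t=m$, then $\Lambda$ is the square. The theorem holds in both cases, and we exclude them from now on.

\subsection{The lower bound}

If $t\ge1$, then $\Lambda$ contains $Z\times[0,1]$, where $Z\subset\mathbb R$ is compact and $\dim_HZ=\log t/\log m$. Such a product has conformal Hausdorff dimension $1+\dim_HZ$ by \cite{BT}. Hence $\Cdim_H\Lambda\ge Q_2$.

Assume now that no column is empty, and let $D$ be quasisymmetric to $d$. For each $l$ and $i$, choose a digit $Y(l,i)$ in column $i$, uniformly and independently. For a word $\iota=i_1\dots i_L$, let $E_\iota$ be the set of points with digits $(i_l,Y(l,i_l))_{l\ge1}$, where $(i_l)$ ranges over the extensions of $\iota$.

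The set $E_\iota$ projects onto an interval of length $m^{-L}$ and has height at most $M^{-L}$. Its consecutive pieces $E_{\iota i}$ and $E_{\iota(i+1)}$ contain points with the same first coordinate. By \eqref{Q},
\[
\diam_DE_\iota\le\sum_i\diam_DE_{\iota i}+2m\,\eta\big(3(m/M)^L\big)\diam_DE_\iota .
\]
So for each $\gamma>1$ there is $L_0$ such that $\diam_DE_\iota\le\gamma\sum_i\diam_DE_{\iota i}$ whenever $L\ge L_0$. By compactness, $\diam_DE_\iota\ge c>0$ for words of length $L_0$. Neither $L_0$ nor $c$ depends on $Y$.

Let $\mathcal Q$ be a finite family of approximate squares, of levels $L(Q)\ge L_0$, such that every digit sequence has the prescribed digits of some member. Iterating the last inequality gives $c\le\sum\gamma^{L(Q)}\diam_DQ$, where the sum is over the $Q\in\mathcal Q$ whose digits satisfy $j_l=Y(l,i_l)$ for $l\le\theta L(Q)$. Taking expectations,
\begin{equation}\label{exp}
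c\le\sum_{Q\in\mathcal Q}P(Q)\gamma^{L(Q)}\diam_DQ,\qquad P(Q)=\prod_{l\le\theta L(Q)}N_{i_l}^{-1}.
\end{equation}
If $\dim_H(\Lambda,D)<p$, there are such families with $\sum(\diam_DQ)^p$ arbitrarily small. Indeed, take a finite open cover, replace each of its sets by the approximate squares of comparable size that meet it, and use \eqref{Q}.

Suppose $1<p<1+s_*$, and let $p'=p/(p-1)$. The sum
\[
\sum_{L(Q)=L}P(Q)^{p'}=z^{\lfloor\theta L\rfloor}m^{L-\lfloor\theta L\rfloor}
\]
over all approximate squares of level $L$ decays exponentially in $L$. For $\gamma$ close to $1$, H\"older's inequality therefore contradicts \eqref{exp}.

Suppose $p<1$. The carpet is uniformly perfect, so $\diam_DQ\le C\xi^{L(Q)}$ for some $\xi<1$ by \cite[Corollary 11.5]{He}. With $\gamma=\xi^{p-1}$, the right side of \eqref{exp} is at most $C'\sum(\diam_DQ)^p$, again a contradiction. Thus $\Cdim_H\Lambda\ge Q_1$.

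\subsection{Construction of the metric}

Fix $p>\max\{Q_1,Q_2\}\ge1$ and put $t_*=\max\{t,1\}$. The numbers
\[
\kappa_1=(p-1)\log m-\log t_*,\qquad \kappa_2=(p-1)\big(\theta\log z+(1-\theta)\log m\big)
\]
are positive; $\kappa_2$ is used only when no column is empty. We choose parameters in the following order:
\begin{itemize}
\item a small $\delta>0$, an integer $J\ge2$ with $\theta^J\le\delta$, and $\delta'=\delta/J$;
\item a large integer $\sigma$;
\item a multiple $k$ of $\sigma$ with $7\sigma/(\theta k)\le\delta'/2$, and $a=m^{-k}$;
\item a small constant floor $\e$.
\end{itemize}
Constants implicit in $O(\cdot)$ depend only on the carpet and $p$. Put $L_i=k\lceil\theta^{-i}\rceil$.

Divide the digit positions into consecutive \emph{blocks} of length $\sigma$, and into \emph{windows} $W_j=(jk,(j+1)k]$, $j\ge0$. The \emph{core} of a window is obtained by deleting its first and last blocks. A block is \emph{late} if it lies in $(L_{i-1},L_i]$ for some positive multiple $i$ of $J$, and \emph{early} otherwise.

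Consider a sequence $(i_l)$ of nonempty columns. A block is \emph{special} if its digits are all full columns, or all $0$, or all $m-1$. There are at most $3t_*^\sigma$ special words of length $\sigma$. The window $W_j$ is \emph{thick} if at most one of the blocks contained in $(\theta jk+\sigma,\theta(j+1)k-\sigma]$ is not special. We write $\omega_j$ for the word in the core of $W_j$.

Suppose no column is empty. For a word $\beta$ of length $\sigma$, let $N(\beta)$ be the product of the $N_i$ over its digits. Define probability weights on the non-special words by
\[
b(\beta)=N(\beta)^{-1/(p-1)}/Z\ \text{ in early blocks},\qquad b(\beta)=1/Z'\ \text{ in late blocks},
\]
and put $b=0$ on special words. Since $t<m$, the normalizing constants satisfy $Z\ge z^\sigma/2$ and $Z'\ge m^\sigma/2$ for large $\sigma$. Let $\mu_j$ be the product of these weights over the blocks in the core of $W_j$.

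If some column is empty, let $\mu_j$ instead be the unit mass at a core word containing that column. Then $\mu_j(\omega_j)=0$ for every sequence of nonempty columns. In both cases put
\[
\rho_j=\e+\mu_j(\omega_j)+14a\,\mathbf 1_{\{W_j\text{ is thick}\}} .
\]

\begin{Lem}\label{carpetmetric}
There are a metric $D$ quasisymmetric to $d$ and a constant $C$ such that $\diam_DQ\le C\prod_{j<n}\rho_j$ for every approximate square $Q$ of level $nk$.
\end{Lem}

\begin{proof}
Let $w=(w_1,w_2)\in T_j$ and $R=a^j$. We construct $f_w(x)=\min\{\alpha_1(x_1),\alpha_2(x_2)\}$, where $\alpha_i$ is a cutoff for $[w_i-R,w_i+R]$ on the line. For finitely many levels $j$ any choice will do, so we assume that $j$ is large.

Each of the intervals $(w_1-2R,w_1-R)$ and $(w_1+R,w_1+2R)$ contains an $m$-adic interval of level $jk+\sigma$. Its $m$-adic subintervals $I_\omega$ of level $(j+1)k-\sigma$ are indexed by core words $\omega$. Let $\alpha_1$ be the step function that crosses each of the two intervals monotonically, with a jump of size $\mu_j(\omega)$ at the midpoint of $I_\omega$. The length of $I_\omega$ exceeds $14a^{j+1}$. So, for any coding of $x\in\Lambda$, the oscillation of $\alpha_1$ within distance $7a^{j+1}$ of $x_1$ is at most $\mu_j(\omega_j)$.

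Let $\Sigma=\{x\in\Lambda:|x_1-w_1|\le3R\}$. Since $j$ is large, the codings of points of $\Sigma$ have at most two different prefixes $i_1\dots i_{\lfloor\theta(j+1)k\rfloor}$. If there are two, they have the form
\[
(\iota,i,m-1,\dots,m-1)\quad\text{and}\quad(\iota,i+1,0,\dots,0).
\]
If $W_j$ is thick for every such prefix, let $\alpha_2$ be $R^{-1}$-Lipschitz. Its oscillation within distance $7a^{j+1}$ of any point is at most $14a$.

Otherwise one prefix has two non-special blocks in $(\theta jk+\sigma,\theta(j+1)k-\sigma]$. If there are two prefixes, the later of these blocks is not contained in the constant tail, so the earlier one lies in $\iota$. In either case there is a position $l$ in this range at which all codings of points of $\Sigma$ have the same non-full column $i_l$. Choose $e$ with $(i_l,e)\notin\mathcal D$. The second coordinates of $\Sigma$ avoid the interior of every $M$-adic interval of level $l$ with last digit $e$.

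We have $M^{1-l}<R/3$ and $M^{-l}>14a^{j+1}$. So each of $(w_2-2R,w_2-R)$ and $(w_2+R,w_2+2R)$ contains such an interval. Let $\alpha_2$ be the indicator of the segment joining their midpoints. It is constant within distance $7a^{j+1}$ of $x_2$ for every $x\in\Sigma$.

If $x\notin\Sigma$, then $f_w=0$ on $B(x,7a^{j+1})$. In all cases, therefore, $\e+\osc(f_w;B(x,7a^{j+1}))\le\rho_j$ for every coding of $x$. An approximate square of level $nk$ lies in $B(x,4a^{n-1})$ for each of its points $x$. Since $\rho_j\ge\e$, the lemma follows from \eqref{d2}.
\end{proof}

\subsection{The upper bound}

For a word $\iota=i_1\dots i_L$ of nonempty columns with $L=nk$, put
\[
c(\iota)=\prod_{j<n}\rho_j^{\,p}\prod_{l\le\theta L}N_{i_l}.
\]
By Lemma~\ref{carpetmetric}, the points with prefix $\iota$ are covered by approximate squares with $\sum(\diam_DQ)^p\le Cc(\iota)$. It suffices to find a family of words with $\sum c(\iota)<\infty$ that contains infinitely many prefixes of every sequence. Then $\dim_H(\Lambda,D)\le p$, which completes the proof of Theorem~\ref{carpet}.

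Call $W_j$ \emph{penalized} if it is not thick and $\mu_j(\omega_j)=0$. In that case $\rho_j=\e$. Let $\Sp(L)$, $\Tk(L)$ and $\Pe(L)$ count the positions up to $L$ that lie in special blocks, thick windows and penalized windows respectively. Put $\nu_i=\Sp(L_i)/L_i$. Our family consists of the words of length $L_i$, with $i$ large, of the following two types:
\begin{itemize}
\item[(I)] $\Pe(L_i)\ge\delta'L_i$;
\item[(II)] $i$ is a multiple of $J$, $\Pe(L_i)<\delta'L_i$, and $|\nu_i-\nu_{i-1}|\le2\delta$.
\end{itemize}

\begin{Lem}
Every sequence has infinitely many prefixes in this family.
\end{Lem}

\begin{proof}
A special block in the core of a window that is not thick makes that window penalized. A thick window $W_j$ accounts for at least $\theta k-5\sigma$ special positions in $(\theta jk,\theta(j+1)k]$. Hence, for multiples $L$ of $k$,
\[
\Sp(L)\le\Tk(L)+\Pe(L)+2\sigma L/k,\qquad(\theta-5\sigma/k)\Tk(L)\le\Sp(\theta L).
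\]
Since $|\theta L_i-L_{i-1}|\le k$, the second inequality gives
\begin{equation}\label{thick}
\Tk(L_i)/L_i\le\nu_{i-1}+5\sigma/(\theta k)+o(1).
\end{equation}
Suppose that only finitely many prefixes have type (I). Then $\nu_i\le\nu_{i-1}+2\delta'$ for all large $i$. If only finitely many have type (II) as well, then $\nu_i<\nu_{i-1}-2\delta$ for all large multiples $i$ of $J$. For these $i$,
\[
\nu_i-\nu_{i-J}<-2\delta+2(J-1)\delta'=-2\delta' .
\]
This is impossible, since $0\le\nu_i\le1$.
\end{proof}

\begin{Lem}
For a suitable choice of the parameters, $\sum c(\iota)<\infty$ over this family.
\end{Lem}

\begin{proof}
Write $L=L_i$. Since $\rho_j\le3$, the words of type (I) contribute at most $(mM)^L3^{pL/k}\e^{p\delta'L/k}$. This is at most $e^{-L}$ if $\e$ is small. We also require that $\e\le a$, and that $\e$ be at most each of the finitely many positive values taken by the $\mu_j$.

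Now let $\iota$ have type (II), and put $\nu=\nu_{i-1}$. We label its blocks as follows. A special block in the core of a thick window gets the label F. A block in the core of a window that is neither thick nor penalized gets the label N; such a block is not special. All other blocks are \emph{exceptional}. We also declare exceptional the blocks up to $L_{i-J}$ and those within distance $k$ of $\theta L$. Then the non-exceptional blocks before $\theta L$ are early, and those after $\theta L$ are late.

All but $O(\delta)L$ special positions lie in F-blocks. Moreover, $\Sp(L)=\nu L+O(\delta)L$ and $\Sp(\theta L)=\nu\theta L+O(\delta)L$. By \eqref{thick}, at least $(1-\nu)L-O(\delta)L$ positions lie in N-blocks. Hence $O(\delta)L$ positions are exceptional. Up to errors $O(\delta)L$, the numbers of positions are
\[
\begin{array}{c|cc}
&\text{before }\theta L&\text{after }\theta L\\\hline
\mathrm F&\nu\theta L&\nu(1-\theta)L\\
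\mathrm N&(1-\nu)\theta L&(1-\nu)(1-\theta)L
\end{array}
\]

In a window containing an F-block we have $\mu_j(\omega_j)=0$, so $\rho_j\le15m^{-k}$. In a window containing an N-block we have $\rho_j\le2\mu_j(\omega_j)$. Therefore
\[
\prod_{j<L/k}\rho_j\le15^{L/k}\prod_{\text{F-blocks}}m^{-\sigma}\prod_{\text{N-blocks}}b(\beta).
\]
Fix a labelling that occurs, and sum the resulting bound for $c(\iota)$ over the words with this labelling. The sum is at most $15^{pL/k}$ times a product with one factor for each block. An exceptional block contributes at most $(mM)^\sigma$. The other factors are bounded by
\[
\begin{array}{c|cc}
&\text{before }\theta L&\text{after }\theta L\\\hline
\mathrm F&3(t_*Mm^{-p})^\sigma&3(t_*m^{-p})^\sigma\\
\mathrm N&\sum_\beta b(\beta)^pN(\beta)=Z^{1-p}&\sum_\beta b(\beta)^p=(Z')^{1-p}
\end{array}
\]
Recall that $Z\ge z^\sigma/2$, $Z'\ge m^\sigma/2$ and $\theta\log M=\log m$. Combining the two tables, the logarithm of the sum is at most
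\[
-\big(\nu\kappa_1+(1-\nu)\kappa_2\big)L+O(\delta+1/\sigma)L .
\]
If a column is empty, there are no N-blocks. Then $1-\nu=O(\delta)$, and the term with $\kappa_2$ is absent. There are at most $3^{L/\sigma}$ labellings. So, for small $\delta$ and large $\sigma$, the total contribution of type (II) decays exponentially in $L_i$.
\end{proof}

\begin{Rem}
McMullen's formula \cite{Mc} states that $\dim_H\Lambda=\log_m\sum_iN_i^\theta$. If no column is empty, Jensen's inequality gives
\[
1+s_*\le1+\frac1m\sum_i\log_MN_i\le\dim_H\Lambda ,
\]
with equality throughout exactly when the $N_i$ are all equal. By Theorem~\ref{carpet}, a carpet with more than one point therefore satisfies $\Cdim_H\Lambda=\dim_H\Lambda$ if and only if all $m$ numbers $N_i$ are equal, or every nonempty column is full.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{An} Anttila, 2026; Theorems A and B of the work cited as [Ant26] in the current version of \cite{BHL}.
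\bibitem{BHL} I. Binder, H. Hakobyan and W.-B. Li, \emph{Conformal dimension of the Brownian graph}, Duke Math. J. 174 (2025); arXiv:2309.02350.
\bibitem{BT} C. J. Bishop and J. T. Tyson, \emph{Locally minimal sets for conformal dimension}, Ann. Acad. Sci. Fenn. Math. 26 (2001).
\bibitem{CP} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{EB} S. Eriksson-Bique, \emph{Equality of different definitions of conformal dimension for quasiself-similar and CLP spaces}, Ann. Fenn. Math. 49 (2024), 405--436.
\bibitem{Fu} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{Ha} H. Hakobyan, \emph{Conformal dimension: Cantor sets and Fuglede modulus}, Int. Math. Res. Not. (2010).
\bibitem{He} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.
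\bibitem{KOR} A. K\"aenm\"aki, T. Ojala and E. Rossi, \emph{Rigidity of quasisymmetric mappings on self-affine carpets}, Int. Math. Res. Not. (2018).
\bibitem{KL} S. Keith and T. Laakso, \emph{Conformal Assouad dimension and modulus}, Geom. Funct. Anal. 14 (2004).
\bibitem{Ki} J. Kigami, \emph{Weighted partition of a compact metrizable space, its hyperbolicity and Ahlfors regular conformal dimension}, arXiv preprint, 2018.
\bibitem{Ma} J. M. Mackay, \emph{Assouad dimension of self-affine carpets}, Conform. Geom. Dyn. 15 (2011), 177--187.
\bibitem{MT} J. M. Mackay and J. T. Tyson, \emph{Conformal Dimension: Theory and Application}, Amer. Math. Soc., 2010.
\bibitem{Mc} C. McMullen, \emph{The Hausdorff dimension of general Sierpi\'nski carpets}, Nagoya Math. J. 96 (1984).
\bibitem{MiT} J. Miller and Y. Tian, \emph{The conformal dimension of the Brownian sphere is two}, arXiv:2603.24473.
\bibitem{Mu} M. Murugan, \emph{Conformal Assouad dimension as the critical exponent for combinatorial modulus}, Ann. Fenn. Math. 48 (2023); arXiv:2209.01187.
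\bibitem{Pa} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).
\end{thebibliography}
\end{document}
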